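\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Mer}{\mathcal{M}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[subsection]
\newtheorem{rem}[defn]{Remark}
\newtheorem{cons}[defn]{Construction}
\newtheorem{nota}[defn]{Notation}
\theoremstyle{plain}
\newtheorem{Prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{fact}[defn]{Fact}
\newtheorem{asser}{Claim}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\begin{document}

\title[Algebraic relations and geodesic flows]{Algebraic relations and geodesic flows:\\
\footnotesize\mdseries Independence of geodesics in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

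\begin{abstract}
We determine the algebraic relations between generic geodesics of compact real algebraic manifolds of negative curvature, in every dimension. The manifolds lie in Euclidean spaces and are assumed to be in general position at infinity, which a general linear change of coordinates always achieves. Every relation comes from an isometry: Zariski-dense geodesics, no two of which correspond under an algebraic local isometry, are algebraically independent. They remain so over the field of all meromorphic functions on the complex plane.

The main step is a rigidity theorem, which says that a finite algebraic correspondence between two such geodesic flows is induced by an isometry.
\end{abstract}

\maketitle

Jacobi integrated the geodesics of the ellipsoid by means of an algebraic first integral and of abelian integrals. In negative curvature Hadamard found a motion of another nature, and Anosov \cite{Ano} proved that the geodesic flow of a compact negatively curved manifold is hyperbolic and mixing. One expects the functions describing such a motion to be as unrelated to each other as the symmetries of the manifold allow.

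The model theory of differentially closed fields divides this expectation into two problems. The first is to show that the equation is \emph{minimal and disintegrated}, so that all relations between its generic solutions come from finite correspondences between two of them. The trichotomy of Hrushovski and Sokolovi\'c \cite{HS} is the main tool here. The second problem is to find these correspondences, and the trichotomy says nothing about it. In order greater than one, the answer is known mostly for equations of a special form. Painlev\'e transcendents are treated in \cite{Nis,NP}, and the $j$-function and other Fuchsian functions in \cite{FS,CFN}.

Jaoui proposed in \cite{J1} to study geodesics from this point of view. He proved that weak mixing implies orthogonality to the constants, and applied this to negative curvature in \cite{J2}, where minimality and disintegration are predicted. He established disintegration for surfaces in \cite{J3}. These results leave open whether two given geodesics are independent, even on a surface. This article answers the question for generic geodesics in all dimensions, under one general position hypothesis.
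\medskip

\textbf{Geodesic equations.} As in \cite{J2}, a \emph{pseudo-Riemannian variety} is a smooth irreducible complex variety $V$ with a nondegenerate algebraic symmetric form $g$. We always assume $n=\dim V\geq2$. The unit bundle
$$SV=\{\xi\in TV \mid g(\xi,\xi)=1\}$$
is irreducible of dimension $2n-1$ and carries the geodesic vector field $v$. A \emph{geodesic} is a germ $\gamma=(q,\dot q):(\C,0)\to SV$ of an integral curve of $v$. It is \emph{generic} if its image is Zariski-dense in $SV$.

We call $V$ \emph{negatively curved} if $(V,g)$ is defined over $\R$ and $V(\R)$ has a compact connected component $M$ on which $g$ is Riemannian with negative sectional curvature. Almost every real geodesic is then dense in the unit bundle $SM$, hence generic. When $n=2$, every geodesic that is not an algebraic curve is generic (Corollary \ref{surfaces}).

We call $V$ \emph{Euclidean} if it is locally closed in some $\C^N$ and $g$ is the restriction of $\sum dq_i^2$. Every compact connected nonsingular algebraic subset of $\R^N$ of dimension at least two gives such a variety. Orthogonality in $\C^N$ refers to the bilinear form $\sum q_i^2$, while $|\cdot|$ is the Hermitian norm. A Euclidean variety is \emph{in general position} if
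$$(G):\ \begin{cases}\text{there are no }q_k\in V\text{ with }|q_k|\to\infty\text{ and nonzero }\eta_k\perp T_{q_k}V\\ \text{such that }[q_k]\text{ and }[\eta_k]\text{ have the same limit in }\PP^{N-1}.\end{cases}$$
Suppose that the projective closure of $V$ is smooth and transverse to the hyperplane at infinity. Then $(G)$ says that its trace on this hyperplane is transverse to the quadric $\sum q_i^2=0$, a condition familiar from the Euclidean distance degree \cite{DHOST}. Any $V$ satisfies $(G)$ after a linear change of coordinates taken in a dense Zariski-open subset of $\mathrm{GL}_N$ (Proposition \ref{general}).
\medskip

\textbf{Independence of geodesics.} An \emph{isometric correspondence} between $(V,g)$ and $(V',g')$ is an irreducible closed subvariety $C\subset V\times V'$, dominant and generically finite over both factors, on which $g$ and $g'$ have the same pullback. Geodesics $(q,\dot q)$ and $(q',\dot q')$ are \emph{congruent} if the curve $(q,q')$ lies in such a correspondence. Let $\Mer$ be the field of meromorphic functions on $\C$.

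\begin{thmx}\label{A}
Let $V_1,\dots,V_r$ be negatively curved Euclidean varieties in general position, not necessarily distinct, of dimensions $n_1,\dots,n_r$. Let $\gamma_i$ be a generic geodesic of $V_i$. The following are equivalent:
\begin{itemize}
\item[(i)] $\gamma_i$ and $\gamma_j$ are not congruent for $i\neq j$.
\item[(ii)] The curve $(\gamma_1,\dots,\gamma_r)$ is Zariski-dense in $SV_1\times\dots\times SV_r$.
\item[(iii)] $\trdeg\big(\Mer(\gamma_1,\dots,\gamma_r)/\Mer\big)=\sum_i(2n_i-1)$.
\end{itemize}
\end{thmx}

For real geodesics, (i) holds as soon as no isometry between the universal covers of two of the manifolds carries a lift of $\gamma_i$ to a lift of $\gamma_j$ (Remark \ref{real}). The two implications from (i) to (iii) have different sources, which we describe in turn.
\medskip

\textbf{Correspondences and isometries.} An \emph{invariant correspondence} between $SV$ and $SV'$ is an irreducible closed subvariety of $SV\times SV'$ that is invariant under the product vector field, and is dominant and generically finite over both factors. An isometric correspondence induces one through its differential.

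\begin{thmx}\label{B}
Let $V$ be a negatively curved pseudo-Riemannian variety, and let $V'$ be a Euclidean variety in general position. Every invariant correspondence between $SV$ and $SV'$ is induced by an isometric correspondence.
\end{thmx}

This is an algebraic counterpart of the rigidity of geodesic flows under conjugacy, which Otal \cite{Ota} and Croke \cite{Cro} proved for surfaces. Their theorems do not apply here. A correspondence is multivalued, may have poles, and need not send real points to real points. We show instead that symmetric functions of the position on $V'$ are polynomial in the velocity on $V$, and we bound their degree by tensor tomography \cite{GK,CS}. The idea of controlling a correspondence through the absence of invariant hypersurfaces comes from the study of Painlev\'e equations \cite{Nis,NP}.
\medskip

\textbf{Meromorphic functions.} The passage from $\C$ to $\Mer$ rests on the following statement, which needs no curvature assumption. Its proof adapts the method of Wiman and Valiron, in the form due to Macintyre \cite{Mac}, to finitely valued functions.

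\begin{thmx}\label{C}
Let $V$ be a Euclidean variety in general position. A geodesic of $V$ that is algebraic over $\Mer$ is algebraic over $\C(t)$.
\end{thmx}

\textbf{Finiteness and general metrics.} Following \cite{J1}, let $\mathcal I_r^{gen}(SV,v)$ be the set of irreducible invariant subvarieties of $(SV)^r$ that dominate each factor. For the equation of the $j$-function the analogous set is infinite for $r=2$, because of Hecke correspondences \cite{FS}.

\begin{thmx}\label{D}
\begin{itemize}
\item[(i)] Let $V$ be a negatively curved Euclidean variety in general position. If $M$ is not locally symmetric, then $\mathcal I_r^{gen}(SV,v)$ is finite for every $r$.
\item[(ii)] Every metric of negative curvature on a compact connected manifold is a $C^\infty$-limit of metrics induced by real algebraic embeddings in Euclidean spaces, for which any distinct generic geodesics are algebraically independent over $\Mer$.
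\end{itemize}
\end{thmx}

We do not know whether Theorem \ref{A} holds without $(G)$, and we do not treat non-generic geodesics.
\medskip

\textbf{Organization of the article.} The first part proves minimality and disintegration, which reduces Theorem \ref{A} to Theorems \ref{B} and \ref{C}. The second part draws two algebraic consequences from negative curvature. The third studies condition $(G)$ and proves Theorem \ref{C}. The fourth proves Theorems \ref{B}, \ref{A} and \ref{D}.

\tableofcontents

\section{Minimality and disintegration}

In this part and the next, $V$ is a negatively curved pseudo-Riemannian variety, with no hypothesis at infinity. As in \cite{J3}, we compare invariant algebraic distributions with the Anosov splitting. The Liouville form lets us do this in every dimension.

\subsection{Dynamical and model-theoretic background}

\begin{nota}
Put $X=SV$ and $K=\C(X)$. The derivation $v$ extends uniquely to an algebraic closure $\overline K$. The Liouville form $\alpha=g(\dot q,dq)$ satisfies
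$$\alpha(v)=1,\qquad \mathcal L_v\alpha=0,\qquad \alpha\wedge(d\alpha)^{n-1}\neq0.$$
Let $(\phi_t)$ be the real flow on $SM\subset X(\R)$, and let $\mu$ be the Liouville probability measure. A proper subvariety of $X$ meets $SM$ in a nowhere dense set of measure zero.
\end{nota}

\begin{fact}[\cite{Ano,Bow}]\label{anosov}
On $SM$ we have $\ker\alpha=E^s\oplus E^u$, where $d\phi_t$ contracts $E^s$ exponentially as $t\to+\infty$, and $E^u$ as $t\to-\infty$. The flow is mixing for $\mu$, and its closed orbits are dense.

It also has the following specification property. Let $c$ be a closed orbit, $U$ a nonempty open set and $\varepsilon>0$. There is $\ell$ such that, for every $k$, some closed orbit meets $U$ and consists of an arc that $\varepsilon$-shadows $c$ for $k$ periods and an arc of length at most $\ell$.
\end{fact}

In particular there is a dense orbit. So continuous invariant functions on $SM$ are constant, and the constants of $\overline K$ are $\C$. By \cite[Th\'eor\`eme B]{J1}, the generic type of $(X,v)$ is orthogonal to the constants.

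We work in a saturated differentially closed field containing the field of meromorphic germs at $0$, hence containing $\Mer$. A generic geodesic realizes the generic type of $(X,v)$ over $\C$.

\begin{fact}\label{MT}
Let $(Y,w)$ be an irreducible complex variety of positive dimension with a vector field. Suppose that its generic type $p$ is orthogonal to the constants.
\begin{itemize}
\item[(a)] \cite[Theorem 1.3]{JM} If $\overline{\C(Y)}$ has no differential subfield $F\supset\C$ with $0<\trdeg(F/\C)<\dim Y$, then $p$ is minimal.
\item[(b)] \cite{HS}, see \cite[\S1.3]{J1}. If $p$ is minimal, then it is disintegrated.
\end{itemize}
\end{fact}

The theorem quoted in (a) has one further case, that of covers of translation-invariant fields on abelian varieties. Orthogonality to the constants excludes it.

\begin{lem}\label{trivial}
Let $a_1,\dots,a_r$ realize minimal disintegrated types over $\C$, no two of them being interalgebraic over $\C$. Let $B\supset\C$ be a differential field over which no $a_i$ is algebraic. Then $a_1,\dots,a_r,B$ are independent over $\C$.
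\end{lem}

\begin{proof}
For $B=\C$ this is standard: orthogonal types contribute no relation, and nonorthogonal disintegrated minimal types have interalgebraic realizations over the base \cite[Chapter 2, \S5]{Pil}.

In general, extend $\bar a=(a_1,\dots,a_r)$ to a Morley sequence $\bar a,\bar a^1,\bar a^2,\dots$ over $\mathrm{acl}(B)$. If some $a_i$ were interalgebraic over $\C$ with a coordinate of some $\bar a^j$, it would be algebraic over $B$. So by the first case, $\bar a$ is independent over $\C$ from $(\bar a^j)_{j\geq1}$. The canonical base of $\mathrm{tp}(\bar a/\mathrm{acl}(B))$ is definable over this sequence. Hence $\bar a$ is independent from $B$ over $\C$.
\end{proof}

\subsection{Invariant one-forms}

\begin{lem}\label{recurrence}
A probability measure on $T^*SM\otimes\C$ that is invariant under the cotangent lift of $(\phi_t)$ is carried by the line bundle $\C\alpha$.
\end{lem}

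\begin{proof}
A covector that does not vanish on $E^s$ tends to infinity as $t\to+\infty$. One that does not vanish on $E^u$ tends to infinity as $t\to-\infty$. By Poincar\'e recurrence, almost every covector vanishes on $E^s\oplus E^u=\ker\alpha$.
\end{proof}

\begin{rem}\label{transport}
Represent a finite extension $L$ of $K$ by a finite \'etale cover $X_L\to X_0$ of a dense Zariski-open subset of $X$. Suppose that $x$ and $\phi_T(x)$ lie in $SM\cap X_0$. The orbit of $x$ is holomorphic on a thin rectangle around $[0,T]$, where it leaves $X_0$ at finitely many times. Lifting a path that avoids these times gives a bijection between the fibres of $X_L$ over $x$ and over $\phi_T(x)$. The linearized flow along this path is $d\phi_T$, since the rectangle is simply connected.

Consequently, if a one-form or a subbundle of the cotangent bundle of $X_L$ is invariant under $v$, then $d\phi_T$ carries its finitely many values at $x$ to its values at $\phi_T(x)$, with multiplicities.
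\end{rem}

\begin{Prop}\label{forms}
If $\beta\in\Omega^1_{\overline K/\C}$ satisfies $\mathcal L_v\beta=0$ and $\beta(v)=1$, then $\beta=\alpha$.
\end{Prop}

\begin{proof}
Choose a cover $X_L\to X_0$, of degree $d$, on which $\beta$ is regular. Let $\beta_1(x),\dots,\beta_d(x)$ be its values at $x$. By Remark \ref{transport}, the measure $\int\frac1d\sum_j\delta_{\beta_j(x)}\,d\mu(x)$ is invariant. By Lemma \ref{recurrence}, we have $\beta_j(x)=\alpha_x$ for almost every $x\in SM$. These points are Zariski-dense.
\end{proof}

\subsection{Algebraic factors}

\begin{defn}
A \emph{factor} is an algebraically closed differential field $F$ with $\C\subsetneq F\subset\overline K$. We write $N_F\subset\Omega^1_{\overline K/\C}$ for the $\overline K$-span of the $df$ with $f\in F$.
\end{defn}

\begin{lem}\label{conormal}
Every factor $F$ satisfies $\alpha\in N_F$.
\end{lem}

\begin{proof}
The space $N_F$ is stable under $\mathcal L_v$. It does not annihilate $v$, because $F$ contains nonconstants. Choose a cover $X_L\to X_0$ on which $N_F$ is a subbundle that nowhere annihilates $v$.

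Let $x\in SM\cap X_0$ be periodic, and let $N\subset T_x^*X$ be a value of $N_F$. By Remark \ref{transport}, some iterate $A$ of the linearized return map preserves $N$. Now $A$ fixes $\alpha_x$ and has no eigenvalue of modulus one on the annihilator of $v$. The projection onto $\C\alpha_x$ along this annihilator is therefore a polynomial in $A$, and it preserves $N$. Hence $\alpha_x\in N$. The periodic points are Zariski-dense, so $\alpha\in N_F$.
\end{proof}

\begin{Prop}\label{minimal}
The generic type of $(X,v)$ is minimal and disintegrated.
\end{Prop}

\begin{proof}
Let $F$ be a factor of least transcendence degree. It is the algebraic closure of the function field of a vector field. The generic type of this vector field is orthogonal to the constants, hence minimal and disintegrated by Fact \ref{MT}. It suffices to prove that $F=\overline K$.

Suppose that $F'\neq F$ is another factor of least transcendence degree. By minimality, $F$ and $F'$ are algebraically independent over $\C$. Then $N_F\cap N_{F'}=0$, contrary to Lemma \ref{conormal}. So $F$ is unique, and is stable under $\mathrm{Gal}(\overline K/\R(X))$. It is thus algebraic over $F\cap\R(X)$. This field defines a dominant rational map $\pi:(X,v)\dashrightarrow(Y,w)$ over $\R$.

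Shrink $Y$ so that it is smooth and $w$ is regular. Let $X_0$ be a dense open subset on which $\pi$ is a smooth morphism. By Lemma \ref{conormal}, there is a morphism $a:X_0\to T^*Y$ over $Y$ with $\alpha_x=a(x)\circ d\pi_x$. For $x,x'\in SM\cap X_0$ with $\pi(x)=\pi(x')$, put
$$\beta(x,x')=a(x')\circ d\pi_x\in T_x^*SM.$$
This covector takes the value $1$ on $v$. Since $\pi$ intertwines the local flows and $\alpha$ is invariant, we have for small $t$
$$\pi(\phi_tx)=\pi(\phi_tx'),\qquad \beta(\phi_tx,\phi_tx')\circ d\phi_t=\beta(x,x').$$
By meromorphic continuation in $t$, these identities hold whenever $\phi_tx$ and $\phi_tx'$ lie in $X_0$.

Disintegrate $\mu=\int\mu_y\,d(\pi_*\mu)(y)$. The first identity shows that the probability measure $\int\mu_y\otimes\mu_y\,d(\pi_*\mu)(y)$ is invariant under $\phi_t\times\phi_t$. The second shows that its image under $\beta$ is invariant. By Lemma \ref{recurrence}, we get $\beta(x,x')=\alpha_x$, that is $a(x)=a(x')$, for almost every pair.

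The $\mu_y$ have smooth positive densities on the real fibres of $\pi$. So the differential of $a$ along the fibres vanishes almost everywhere on $SM$, hence identically. Thus $\alpha$ comes from $\Omega^1_{F/\C}$. Since $\alpha\wedge(d\alpha)^{n-1}\neq0$, the transcendence degree of $F$ is $2n-1$.
\end{proof}

\section{Regular functions and invariant hypersurfaces}

The fibres of $SV\to V$ are affine quadrics, so a regular function on $SV$ is a polynomial in the velocity. We show that $v$ raises its degree by exactly one, and that $SV$ has no invariant hypersurface. Both statements rest on the following theorem. A symmetric tensor is viewed as a function on $SM$.

\begin{fact}[\cite{CS}; \cite{GK} for surfaces]\label{tomography}
Let $f$ be a smooth symmetric $m$-tensor on a compact negatively curved manifold. Suppose that its integral over every closed geodesic vanishes. Then $f=vh$ for a smooth symmetric $(m-1)$-tensor $h$ if $m\geq1$, and $f=0$ if $m=0$.
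\end{fact}

\subsection{Degree in the velocity}

\begin{defn}
A regular function $s$ on $SV$ is uniquely a finite sum $\sum s_j$, where $s_j$ is a regular trace-free symmetric $j$-tensor on $V$. Its \emph{degree} $\deg s$ is the largest $j$ with $s_j\neq0$.
\end{defn}

\begin{Prop}\label{degree}
If $s\in\mathcal O(SV)$ and $\deg s\geq1$, then $\deg(vs)=\deg s+1$.
\end{Prop}

\begin{proof}
Let $m=\deg s$. The field $v$ sends $j$-tensors to $(j+1)$-tensors, so $\deg(vs)\leq m+1$. Suppose that $\deg(vs)\leq m$. Multiplying by powers of $g$, write $vs=f_m+f_{m-1}$, where $f_j$ is a symmetric $j$-tensor.

The involution $\xi\mapsto-\xi$ reverses $v$. So $f_m$ and $f_{m-1}$ are the derivatives of the even and odd parts of $s$, in some order. Their integrals over closed geodesics of $M$ vanish. By Fact \ref{tomography}, there is a smooth function $h$ on $SM$, polynomial of degree at most $m-1$ on each fibre, with $v(s-h)=0$. Hence $s-h$ is constant, and $s_m$ vanishes on $M$. This is impossible, since $M$ is Zariski-dense in $V$.
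\end{proof}

We will read the degree as an order of pole along the null cone.

\begin{cons}\label{chart}
Identify $TV$ with $T^*V$ by $g$, and let $H(p)=\frac12g(p,p)$. Near a general point of a component of the null cone $\{H=0\}$, complete $H$ to holomorphic Darboux coordinates $(H,\tau,y)$ in which the Hamiltonian field of $H$ is $\partial_\tau$. On the double cover with coordinates $(\lambda,\tau,y)$, where $\lambda^2=2H$, the map $p\mapsto p/\lambda$ sends $\{\lambda\neq0\}$ to $SV$. We call this a \emph{null chart}. On functions pulled back from $SV$ we have
\begin{equation}\label{vtau}
v=\lambda^{-1}\partial_\tau .
\end{equation}
The Poisson bracket takes the form
\begin{equation}\label{poisson}
\{f,h\}=\lambda^{-1}(\partial_\lambda f\,\partial_\tau h-\partial_\tau f\,\partial_\lambda h)+\{f,h\}_y,
\end{equation}
where the last term involves only derivatives in $y$.

A function $s\in\mathcal O(SV)$ pulls back to $\sum\lambda^{-j}s_j(p)$. A nonzero trace-free tensor is not divisible by $H$, so it does not vanish on the whole null cone. Fix one null chart on each component of the null cone. Then \emph{$\deg s$ is the largest order of pole of $s$ along $\lambda=0$ in these charts}.
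\end{cons}

\subsection{Invariant hypersurfaces}

\begin{Prop}\label{hypersurface}
No algebraic hypersurface of $SV$ is invariant under $v$.
\end{Prop}

\begin{proof}
Let $I$ be an irreducible invariant hypersurface. The preimage of a hypersurface of $V$ is not invariant, because some unit vector is transverse to that hypersurface. So $I$ dominates $V$.

Let $\widehat I\subset TV$ be the closed cone over the union of $I$ and its complex conjugate. It is a real hypersurface, invariant under the geodesic field of $TV$. Locally on $V$ it has a reduced real equation $P_U$, homogeneous in the velocity. Invariance and homogeneity give $vP_U=\ell_UP_U$ for a one-form $\ell_U$. Using a partition of unity on $M$, form $P=\sum\chi_UP_U^2$. Locally, $P$ is the product of $P_U^2$ with a positive function on $M$. Hence
$$vP=\beta P\quad\text{on }SM$$
for a smooth one-form $\beta$ on $M$. The open set $\{P>0\}$ is nonempty, and $\beta$ has zero integral over every closed orbit that meets it.

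Let $c$ be any closed orbit. Apply the specification property to $c$ and $\{P>0\}$. It gives $0=k\int_c\beta+O(k\varepsilon)+O_\varepsilon(1)$ for all $k$ and $\varepsilon$, so $\int_c\beta=0$. By Fact \ref{tomography}, we have $\beta=dh$ for a function $h$ on $M$. Then $e^{-h}P$ is invariant, so it is a nonzero constant on $SM$.

For $x\in M$, the polynomial $P$ is therefore a nonzero constant on the real unit sphere at $x$, hence on the complex quadric over $x$. So the image of $I$ in $V$ misses $M$. But this image contains a dense Zariski-open subset of $V$, a contradiction.
\end{proof}

\begin{cor}\label{surfaces}
If $n=2$, a geodesic is either generic or contained in an algebraic curve.
\end{cor}

\begin{proof}
Its Zariski closure in the threefold $SV$ is irreducible and invariant, so it is not a surface.
\end{proof}

\section{Geodesics near infinity}

In this part $V\subset\C^N$ is a Euclidean variety. Its geodesics satisfy
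\begin{equation}\label{normal}
\ddot q\perp T_qV .
\end{equation}
Thus condition $(G)$ forbids $\ddot q$ to become parallel to $q$ as $q$ tends to infinity. On the other hand, a holomorphic curve behaves in exactly this way near a pole, or near a point of maximum modulus when it grows fast.

\subsection{General position}

\begin{Prop}\label{general}
Let $W\subset\C^N$ be a smooth irreducible variety. For a symmetric form $A$ in a dense Zariski-open set, $W$ satisfies $(G)$ with orthogonality taken with respect to $A$.
\end{Prop}

\begin{proof}
We may assume $\dim W<N$. Let $\mathcal N\subset\PP^N\times\check\PP^{N-1}$ be the closure of the set of pairs $(q,[\eta])$, where $q\in W$ and the covector $\eta$ annihilates $T_qW$. It is irreducible of dimension $N-1$, so its part $\mathcal N_\infty$ over the hyperplane at infinity has dimension at most $N-2$.

If $(G)$ fails for a nondegenerate $A$, then $Ae\in\C\eta$ for some $([e],[\eta])\in\mathcal N_\infty$. For a fixed pair this is a linear condition of codimension $N-1$ on $A$. So these forms lie in a proper subvariety.
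\end{proof}

Since $\mathrm{GL}_N$ acts transitively on nondegenerate forms, this proves the assertion on linear changes of coordinates made in the introduction.

\begin{lem}\label{nopole}
Suppose that $V$ satisfies $(G)$. A convergent Puiseux series $q(t)$ that lies in $V$ and satisfies \eqref{normal} for small $t\neq0$ has no pole at $0$.
\end{lem}

\begin{proof}
If $q=t^{-a}(e+o(1))$ with $a>0$ and $e\neq0$, then $\ddot q=a(a+1)t^{-a-2}(e+o(1))$. This contradicts $(G)$.
\end{proof}

\subsection{Finitely valued functions}

A \emph{$d$-valued holomorphic function} is a holomorphic map to the symmetric power $\mathrm{Sym}^d(\C^N)$. Equivalently, it is a holomorphic map to $\C^N$ from a $d$-sheeted branched cover, which may be disconnected. The symmetric power is an affine variety, so bounded families of such functions are locally equicontinuous and the theorems of Montel and Liouville hold. The Cauchy estimates fail near branch points. The next lemma replaces them.

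\begin{lem}\label{cauchy}
There is a constant $C_d=C(d,N)$ with the following property. Let $h$ be a $d$-valued holomorphic function on a disc of radius $\rho$, with values of norm at most $\varepsilon$. Then some branch of $h$ satisfies $|h'|\leq C_d\varepsilon/\rho$ and $|h''|\leq C_d\varepsilon/\rho^2$ on a nonempty open set.
\end{lem}

\begin{proof}
We argue by induction on $d$, and rescale so that $\rho=\varepsilon=1$. The mean of the $d$ values is holomorphic, with bounded derivatives on $|s|\leq1/2$. Subtracting it, we may assume that $h$ has mean zero and $|h|\leq2$, provided that we find the open set inside $|s|\leq 1/2$. For $j\geq1$, let $m_j$ be the maximum of $|h|$ on $|s|\leq2^{-j}$.

Suppose first that $m_{j+1}\leq m_j/8$ for all $j$. This covers the case $d=1$. The Puiseux expansions of $h$ at $0$ then have order at least $3$, so $h'$ and $h''$ tend to $0$ there.

Otherwise let $j$ be the first index with $m_{j+1}>m_j/8$. Then $m_j\leq16\cdot8^{-j}$. The function $h(2^{-j}s)/m_j$ is bounded by $1$ on the unit disc, and has a value of norm greater than $1/8$ at a point $s_0$ with $|s_0|\leq1/2$. Its values at $s_0$ have mean zero, so they split into two nonempty groups at distance at least $1/(8d)$. By equicontinuity, the splitting persists on a disc about $s_0$ of radius $c=c(d,N)\leq1/4$.

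Each group gives a part of $h$ with fewer than $d$ values, bounded by $m_j$, on a disc of radius $c2^{-j}$. Since $2^jm_j$ and $4^jm_j$ are at most $16$, the induction hypothesis finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{C}}

Let $q$ be algebraic over $\Mer$. It continues to a meromorphic map on a connected Riemann surface $\Sigma$, with a proper projection $t:\Sigma\to\C$ of some degree $d$. Outside a discrete set, this map lies in $V$ and satisfies \eqref{normal}. By Lemma \ref{nopole} it has no pole, so $q$ is a $d$-valued entire function. The maximum of $\log|q|$ over the $d$ values is subharmonic. Hence
$$B(x)=\log\max_{|t|=e^x}|q|$$
is convex and nondecreasing. Let $B'$ be its right derivative. If $B'$ is bounded, the symmetric functions of the values of $q$ are polynomials in $t$, and we are done. Assume that $B'$ is unbounded.

Fix $k\geq1$. There are arbitrarily large $x$ such that
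$$B'\big(x+2k/B'(x)\big)\leq(1+k^{-2})B'(x).$$
Indeed, otherwise a sequence $u_{j+1}=u_j+2k/B'(u_j)$ with $u_0$ large would be bounded while $B'(u_j)\to\infty$. Choose such an $x\geq k$ with $\nu_k=B'(x)\geq k$, and put $x_k=x+k/\nu_k$. Then
\begin{equation}\label{flat}
B(x_k+u/\nu_k)\leq B(x_k)+u+1/k\qquad\text{for }-k\leq u\leq k.
\end{equation}
Let $t_k$ be a point where the maximum defining $B(x_k)$ is attained. Consider the $d$-valued function
$$f_k(s)=e^{-B(x_k)-s}\,q\big(t_ke^{s/\nu_k}\big),\qquad|s|<k.$$
By \eqref{flat} it is bounded by $e^{1/k}$, and one of its values at $0$ has norm $1$. By Montel and Liouville, a subsequence converges locally uniformly to a constant unordered tuple, which contains a vector $e$ of norm $1$.

For large $k$, the values of $f_k$ close to $e$ form a finitely valued function on the unit disc, which tends uniformly to $e$. Apply Lemma \ref{cauchy} to its difference with $e$. We obtain open sets and branches $h_k$ on which $h_k\to e$, $h_k'\to0$ and $h_k''\to0$. Choose a point of each open set outside the discrete exceptional set. There $q=e^{B(x_k)+s}h_k$, and $t^2\frac{d^2}{dt^2}=\nu_k^2\frac{d^2}{ds^2}-\nu_k\frac d{ds}$. So
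$$q=e^{B(x_k)+s}(e+o(1)),\qquad t^2\ddot q=\nu_k^2\,e^{B(x_k)+s}(e+o(1)).$$
Since $B(x_k)\to\infty$, this contradicts \eqref{normal} and $(G)$. \qed

\section{Algebraic relations between geodesics}

We now combine the preceding parts. In the proof of Theorem \ref{B}, curvature is used only on $V$ and general position only on $V'$.

\subsection{Proof of Theorem \ref{B}}

Let $Z\subset SV\times SV'$ be an invariant correspondence, with $V'\subset\C^N$. Then $\dim V'=n$, and $L=\C(Z)$ is a differential extension of $K=\C(SV)$ of finite degree $d$. Let $z=(z_1,\dots,z_N)\in L^N$ be the position on $V'$. We regard $z$ as a $d$-valued algebraic function on $SV$. Its branches send orbits of $v$ to geodesics of $V'$. Put
$$s_{i,k}=\mathrm{Tr}_{L/K}(z_i^k)\in K,\qquad 1\leq i\leq N,\quad k\geq1.$$
We shall prove that these functions depend only on the position on $V$.

\begin{asser}
Each $s_{i,k}$ is regular on $SV$.
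\end{asser}

\begin{proof}
Let $E$ be an irreducible hypersurface of $SV$. By Proposition \ref{hypersurface}, $v$ is transverse to $E$ at a general point. Near such a point choose coordinates $(t,c)$ with $v=\partial_t$ and $E=\{t=0\}$. In this neighbourhood, $Z$ is a finite \'etale cover outside $E$. The branches of $z$ are therefore convergent Puiseux series in $t$, with coefficients holomorphic in $c$. For fixed $c$ they are geodesics of $V'$, so they have no pole by Lemma \ref{nopole}. Thus $s_{i,k}$ has no pole along any hypersurface of the smooth variety $SV$.
\end{proof}

Choose a null chart $(\lambda,\tau,y)$ at a general point of each component of the null cone of $V$ (Construction \ref{chart}). In such a chart, $Z$ pulls back to a finite \'etale cover outside $\lambda=0$. The $d$ branches of $z$ are convergent Puiseux series in $\lambda$, with coefficients holomorphic in $(\tau,y)$.

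Suppose for a contradiction that some branch has a pole. Let $a>0$ be the largest order of pole among all branches in all these charts. Write each branch as
\begin{equation}\label{leading}
z=\lambda^{-a}\big(e(\tau,y)+o(1)\big).
\end{equation}
At least one of the vector-valued coefficients $e$ is not identically zero. These expansions may be differentiated term by term.

\begin{asser}
For every branch, $\partial_\tau^2e=0$.
\end{asser}

\begin{proof}
The Liouville form $\alpha'$ of $SV'$ pulls back to an invariant form on $Z$ with $\alpha'(v)=1$. By Proposition \ref{forms}, we have $\alpha'=\alpha$ on $Z$. Map $Z\times\C^*$ to $T^*V$ and to $T^*V'$ by sending $(\xi,\xi',\lambda)$ to $\lambda\xi$ and to $\lambda\xi'$. The two canonical one-forms pull back to $\lambda\alpha=\lambda\alpha'$, so the two symplectic structures agree. Position coordinates Poisson commute on $T^*V'$. Hence $\{z_i,z_j\}=0$ on each branch, for the bracket of $T^*V$.

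By \eqref{poisson} and \eqref{leading},
$$\{z_i,z_j\}=-a\lambda^{-2a-2}\big(e_i\,\partial_\tau e_j-e_j\,\partial_\tau e_i+o(1)\big).$$
So $\partial_\tau e$ is proportional to $e$ on the open set $\{e\neq0\}$, and therefore so is $\partial_\tau^2e$. By \eqref{vtau}, the acceleration of the geodesic $z$ is
$$v^2z=\lambda^{-a-2}\big(\partial_\tau^2e+o(1)\big),$$
and it is orthogonal to $V'$. If $e$ and $\partial_\tau^2e$ were both nonzero at some $(\tau,y)$, letting $\lambda\to0$ would contradict $(G)$. The claim follows by analytic continuation.
\end{proof}

\begin{asser}
We have $\deg s_{i,k}<ka$ for all $i$ and $k$.
\end{asser}

\begin{proof}
In each chart, $s_{i,k}=\lambda^{-ka}\big(\sum e_i^k+o(1)\big)$, where the sum runs over the $d$ branches. By the previous claim, $\sum e_i^k$ is a polynomial in $\tau$ of degree at most $k$. It is killed by $\partial_\tau^{k+1}$. So \eqref{vtau} and Construction \ref{chart} give
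$$\deg\big(v^{k+1}s_{i,k}\big)<ka+k+1.$$
If $\deg s_{i,k}\geq1$, the left side equals $\deg s_{i,k}+k+1$ by Proposition \ref{degree}. If $\deg s_{i,k}\leq0$ there is nothing to prove.
\end{proof}

The last claim says that $\sum e_i^k=0$ in each chart, for all $i$ and $k$. By Newton's identities every $e$ vanishes. This contradicts the choice of $a$.

So no branch of $z$ has a pole in the null charts. Then $\deg s_{i,k}\leq0$, that is, $s_{i,k}\in\mathcal O(V)$. By Newton's identities again, $z$ is algebraic over $\C(V)$. The closure $C$ of the image of $Z$ in $V\times V'$ therefore has dimension $n$, and it dominates both factors.

Near a general point, $C$ is the graph of a holomorphic map $\sigma$. Applying $v$ to the identity $z=\sigma(q)$ shows that $Z$ is locally the graph of $d\sigma$. Thus $d\sigma$ sends an open set of unit vectors to unit vectors, which gives $\sigma^*g'=g$. Hence $C$ is an isometric correspondence, and it induces $Z$. \qed

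\subsection{Proof of Theorem \ref{A}}

The implications (iii)$\Rightarrow$(ii)$\Rightarrow$(i) are immediate. Assume (i). By Proposition \ref{minimal}, each $\gamma_i$ realizes a minimal disintegrated type over $\C$.

Suppose that $\gamma_i$ and $\gamma_j$ are interalgebraic over $\C$, with $i\neq j$. The Zariski closure of $(\gamma_i,\gamma_j)$ is then an invariant correspondence. By Theorem \ref{B} the two geodesics are congruent, contrary to (i).

Since $\trdeg(\C(\gamma_i)/\C)=2n_i-1>1$, no $\gamma_i$ is algebraic over $\C(t)$. By Theorem \ref{C}, none is algebraic over $\Mer$. Lemma \ref{trivial} with $B=\Mer$ now gives (iii). \qed

\begin{rem}\label{real}
Let $(q,\dot q)$ and $(q',\dot q')$ be congruent generic geodesics lying on the real manifolds $M$ and $M'$. The correspondence containing $(q,q')$ is the Zariski closure of a real curve, so it is defined over $\R$. At a general real time it is the graph of a real-analytic local isometry from $M$ to $M'$. This isometry extends to the universal covers, which are complete, analytic and simply connected. The extension carries a lift of $q$ to a lift of $q'$.
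\end{rem}

\subsection{Finiteness and general metrics}

\begin{proof}[Proof of Theorem \ref{D}(i)]
The universal cover of a compact negatively curved manifold is either symmetric or has a discrete isometry group \cite{Ebe}. Local Killing fields of a simply connected analytic manifold extend globally \cite{Nom}. So $M$ has no nonzero local Killing field. By \cite{CO}, the regular level sets of the scalar curvature invariants are locally the orbits of local Killing fields. Hence there are $n$ such invariants whose differentials are independent at some point.

These invariants define a dominant, generically finite morphism $\kappa:V\to\C^n$. Every isometric self-correspondence of $V$ is an irreducible component of $\{\kappa(x)=\kappa(y)\}$, so there are finitely many. By minimality and Theorem \ref{B}, the set $\mathcal I_2^{gen}(SV,v)$ consists of $(SV)^2$ and of the correspondences that they induce.

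Let $r\geq3$. By Proposition \ref{minimal} and \cite[\S1.3]{J1}, every element of $\mathcal I_r^{gen}(SV,v)$ is a component of an intersection of pullbacks of elements of $\mathcal I_2^{gen}(SV,v)$. There are finitely many such components.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}(ii)]
By the embedded approximation theorem of \cite{J2}, every compact connected Riemannian manifold is a $C^\infty$-limit of nonsingular algebraic subsets of Euclidean spaces. So we may assume that $M\subset\R^N$ is such a subset, with the induced metric. Let $W$ be the smooth locus of its complexification. Since $n\geq2$, we can fix $k\geq1$ with
$$c=\frac{n(n+1)}2\binom{n+k}n-n\binom{n+k+1}n>2n.$$
Let $\iota:\C^N\to\C^{N'}$ be the embedding by all monomials of degrees $1$ to $2k+2$. For a symmetric form $A$ on $\C^{N'}$, let $g_A$ be the restriction of $\iota^*A$ to $W$. The original metric is $g_{A_0}$ for a positive semidefinite $A_0$.

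If $\ell$ is a linear form and $\deg f\leq2k+1$, then
$$f\,(d\ell)^2=d(f\ell)\,d\ell-df\,d(\ell^2/2)$$
is of the form $g_A$. Polynomials of degree $2k+1$ have arbitrary $k$-jets at two points. So for $x\neq y$ in $W$, the linear map $A\mapsto(j^k_xg_A,j^k_yg_A)$ is surjective.

The first term of $c$ is the dimension of the space of $k$-jets of metrics, and the second bounds the dimension of an orbit under changes of coordinates. Hence the forms $A$ for which the two jets are nondegenerate and isometric form a constructible set of codimension at least $c$. As $(x,y)$ varies in dimension $2n<c$, these sets stay inside a proper subvariety. For $A$ outside it, the diagonal is the only isometric self-correspondence of $g_A$.

By Proposition \ref{general}, we may also require that $\iota(W)$ satisfy $(G)$ for $A$. Positive definite forms with both properties exist arbitrarily close to $A_0$, and for these $g_A$ has negative curvature on $M$. In orthonormal coordinates for $A$, the locus of $\iota(W)$ where $g_A$ is nondegenerate is a negatively curved Euclidean variety in general position. Congruent geodesics on it are equal, so Theorem \ref{A} applies to any distinct generic geodesics.
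\end{proof}

\end{document}
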